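# Indistinguishability of the trees of the wired minimal spanning forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons, Peres and Schramm conjectured that no invariant property can distinguish the trees of a minimal spanning forest on a unimodular transitive graph. We prove this for every such graph that satisfies the percolation triangle condition. This class contains $\mathbb Z^d$ for $d\ge 11$, sufficiently spread-out lattices for $d\ge7$ and, by a recent theorem of OpenAI, all nonamenable unimodular transitive graphs. The proof adapts the pivotal-edge argument of Lyons and Schramm to invasion percolation.

## 1. Introduction

Let $G=(V,E)$ be an infinite, connected, locally finite graph with a closed, transitive, unimodular group $\Gamma$ of automorphisms. Fix $o\in V$. Give the edges independent labels $U(e)$, uniform on $[0,1]$.

The *wired minimal spanning forest* $\mathfrak F$ contains an edge $e$ if, in the subgraph of edges with labels below $U(e)$, some endpoint of $e$ has a finite cluster not containing the other endpoint. The *free* forest is defined in the same way without the word "finite". The two forests coincide when $G$ is amenable.

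### Previous results

Lyons and Schramm [LS] proved that the infinite clusters of an invariant insertion-tolerant percolation are indistinguishable. Lyons, Peres and Schramm conjectured the same for minimal spanning forests [LPS, Conjecture 6.11].

- Chifan and Ioana [CI], and Timár [T] by a probabilistic argument, proved the conjecture for the free forest when it differs from the wired one. The trees then have infinitely many ends. These results cover neither the wired forest nor any amenable graph.
- For *uniform* spanning forests, Hutchcroft and Nachmias [HN] also settled the one-ended case, using Wilson's algorithm. Baccelli and Khezeli [BaK] gave another approach. No analogue of Wilson's algorithm is known for minimal forests.
- Bai, Gu and Peres [BGP] recently proved that $\mathfrak F$ has infinitely many trees on $\mathbb Z^d$ for $d\ge11$, and on sufficiently spread-out lattices for $d\ge7$. So the conjecture is not vacuous there.

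To my knowledge, the conjecture was open on all these lattices, and for the wired forest on general nonamenable graphs.

### New results

Call $e$ *$p$-open* if $U(e)\le p$. Let $\tau_p(x,y)$ be the probability that a $p$-open path joins $x$ and $y$. Write $\tau=\tau_{p_c}$, and let $\tau^2,\tau^3$ denote matrix powers. The *triangle condition* is
$$\nabla:=\tau^3(o,o)<\infty .$$

A *colouring* is a measurable map $f:V\times[0,1]^E\to\{0,1\}$ such that $f(gx,gU)=f(x,U)$ for all $g\in\Gamma$, and $f(\cdot,U)$ is almost surely constant on each tree of $\mathfrak F$.

**Theorem 1.** *Under the triangle condition, every colouring is almost surely equal to a deterministic constant. Thus, for every measurable $\Gamma$-invariant property of a tree, either almost surely all trees of $\mathfrak F$ have it, or almost surely none does. The property may depend on the entire labelling.*

**Corollary 2.** *The Lyons–Peres–Schramm conjecture holds, for both the wired and the free forest, on:*

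1. *$\mathbb Z^d$ with $d\ge11$, and sufficiently spread-out lattices with $d\ge7$;*
2. *every nonamenable unimodular transitive graph, in particular every Cayley graph of a finitely generated nonamenable group.*

*Proof.* The triangle condition holds in case 1 by [HS, FH], and in case 2 by [O]. Theorem 1 treats the wired forest. The free forest either equals the wired one or is covered by [T, Theorem 1.2]. ∎

The preprint [O] is used only for case 2. For many nonamenable graphs, such as the hyperbolic ones [H19], the triangle condition was known earlier. I do not prove the conjecture on amenable graphs where the triangle condition fails or is unknown.

The proof of Theorem 1 needs the rate at which invasion percolation approaches criticality. Put $v_1=o$ and $K_n=\{v_1,\dots,v_n\}$. Let $\ell_n$ be the least label of an edge leaving $K_n$, and let $v_{n+1}$ be the outer endpoint of that edge. These edges form the *invasion tree* of $o$. Set $\lambda_n=\sup_{k\ge n}\ell_k$.

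**Theorem 3.** *Under the triangle condition, there is $C<\infty$ such that for all $n,t\ge1$,*
$$\mathbb P\big(t^{-3}<\sqrt n\,(\lambda_n-p_c)\le t\big)\ge 1-Ct^{-2/5}.$$

On high-dimensional lattices, [BGP] obtain closely related estimates from pointwise two-point bounds and Euclidean potential theory. Theorem 3 needs only $\nabla<\infty$.

Theorem 1 also gives a zero–one law for invasion percolation. Any invariant property of the invasion tree that is unaffected by changing finitely many edges has probability $0$ or $1$. Indeed, invasion trees started in the same tree of $\mathfrak F$ differ in finitely many edges [LPS, Proposition 3.4], so such a property defines a colouring.

### The idea

The argument of [LS] runs as follows. By measurability, the colour of $o$ is almost determined by finitely many labels. This is impossible if inserting one distant edge changes the colour at bounded probabilistic cost. In [LS] the edge is found by a transient random walk on the cluster.

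The trees of $\mathfrak F$ are one-ended, hence recurrent, so we use the invasion in place of the walk. We lower the label of a boundary edge of $K_n$ into a window of width about $n^{-1/2}$ above $p_c$. This diverts the invasion into a tree of a chosen colour. We show that on average about $n^{1/2}$ edges can be used. Different edges produce disjoint events, so the total cost is bounded.

Three further ideas are borrowed. The reduction to tail properties in Section 3 parallels [HN]. The recursion in Lemma 4 adapts [KN]. The last-exit argument in Lemma 7 is modelled on [H22, Section 2].

## 2. Preliminaries

Assume $\nabla<\infty$ from now on. Constants $c,C>0$ depend only on $G$. Let $\omega_p$ be the set of $p$-open edges, and let $H_p$ be the set of vertices in its infinite clusters. Put $\theta(p)=\mathbb P(o\in H_p)$, and let $\mathcal C_p$ be the cluster of $o$.

We use the Harris and BK inequalities. We also use the mass-transport principle: $\sum_xF(o,x)=\sum_xF(x,o)$ for every diagonally $\Gamma$-invariant $F\ge0$. The other inputs are the following.

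**(I1)** [AN, AB, BA; see H22, Section 1, for this generality.] We have $0<p_c<1$, and
$$\mathbb E|\mathcal C_p|\le \frac C{p_c-p}\quad(p<p_c),\qquad \mathbb P(|\mathcal C_{p_c}|\ge m)\le Cm^{-1/2},$$
$$c(p-p_c)\le\theta(p)\le C(p-p_c)\quad(p\ge p_c).$$

**(I2)** [AN; H22, Section 1.3.] We have $\tau^3(x,y)\le\nabla$ for all $x,y$, and $\sum_x\big(\tau^2(o,x)\big)^3\le\nabla^2$.

**(I3)** [LPS, Proposition 3.3, Lemma 3.11, Theorem 3.12, Lemma 3.15.] Every invasion tree is contained in $\mathfrak F$. For $p>p_c$, it almost surely meets $H_p$. Since $\theta(p_c)=0$, almost surely every tree of $\mathfrak F$ has one end. Two injective labellings that differ on finitely many edges give forests that differ on finitely many edges.

Let $R(x)=R(x,U)$, the *ray* of $x$, be the unique infinite self-avoiding path from $x$ in $\mathfrak F$. It lies in the invasion tree of $x$. By one-endedness, only finitely many vertices have a ray through any given vertex. For $z$ invaded from $o$, let $\gamma(z)$ be the path from $o$ to $z$ in the invasion tree, which we root at $o$.

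Fix $p>p_c$, and let $v_\sigma$ be the first invaded vertex in $H_p$. From then on a $p$-open boundary edge is always available, so $\ell_k\le p$ for $k\ge\sigma$. If $\sigma>1$, then $\ell_{\sigma-1}>p$, so the other edges leaving $K_{\sigma-1}$ are never used. This proves:

**(F)** The invaded vertices in $H_p$ are exactly $v_\sigma$ and its descendants. They span an infinite $p$-open subtree. Moreover, $v_n\in H_p$ if and only if $\lambda_n\le p$.

In particular, $\limsup_k\ell_k\le p_c$, every ray meets $H_p$, and $x\in H_p$ if and only if $R(x)$ is $p$-open.

Let $\mathcal F_n$ be generated by $v_1,\dots,v_n$ and the labels of all edges touching $K_n$. Put $K_0=\emptyset$ and let $\mathcal F_0$ be trivial. Both $\ell_n$ and $v_{n+1}$ are $\mathcal F_n$-measurable. Given $\mathcal F_n$, the remaining labels are independent and uniform.

An *$r$-arm* from $x$ is an open self-avoiding path of length $r$ starting at $x$. Let $\pi_p(r)$ be the probability that one exists in $\omega_p$. Let $T_r(x,y)\le\tau(x,y)$ be the probability that a $p_c$-open path of length at most $r$ joins $x$ and $y$.

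**Lemma 4.** *Let $r\ge1$ be an integer and let $p_c\le p\le\min(1,p_c+1/r)$.*

- *(a) $\sum_yT_r(x,y)\le Cr$.*
- *(b) For $j\le8r$, a $p$-open path of length at most $j$ joins $x$ and $y$ with probability at most $CT_j(x,y)$.*
- *(c) $\pi_p(r)\le C/r$.*
- *(d) $\tau_p(x,y)\le CT_r(x,y)+Cr^{-2}$.*

*Proof.* Consider the event that some member of a given family of paths of length at most $j$ is open. For $q<q'$, thinning shows that its probability at $q'$ is at most $(q'/q)^j$ times its probability at $q$. This proves (b) and reduces (c) to the case $p=p_c$. Taking $q=p_c(1-\frac1{2r})$ and using (I1) proves (a).

For (c), we use the following form of the BK inequality [BK]. For increasing events $A_y,B_y$ on a finite set of edges,
$$\mathbb P\Big(\bigcup_yA_y\circ B_y\Big)\le(\mathbb P\otimes\mathbb P)\Big(\bigcup_yA_y\times B_y\Big).$$
To see this, let the events $B_y$ read the edges from an independent copy, one edge at a time. No step lowers the probability, because a pair of disjoint witnesses uses that edge at most once.

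Work at $p_c$. Let $A_y$ be the event that an open self-avoiding path with length in $[r,2r]$ joins $o$ to $y$. Let $B_y$ be the event that $y$ has an $r$-arm. Mark vertices independently with probability $1/r$. Given a $3r$-arm from $o$, with probability at least $1/2$ its middle third contains a marked vertex $y$, and then $A_y\circ B_y$ occurs.

Apply the inequality to the marked vertices, and split according to whether the cluster of $o$ in the first copy has more than $m$ vertices. For every real $m>0$ this gives
$$\tfrac12\pi_{p_c}(3r)\le Cm^{-1/2}+\frac mr\,\pi_{p_c}(r)^2.$$
Take $m=(r/\pi_{p_c}(r)^2)^{2/3}$. Then $b(r)=r\pi_{p_c}(r)$ satisfies $b(3r)\le Cb(r)^{2/3}$. So $b$ is bounded on the powers of $3$, and monotonicity of $\pi_{p_c}$ gives (c).

Finally, a self-avoiding path from $x$ to $y$ of length greater than $r$ contains edge-disjoint $\lceil r/2\rceil$-arms from $x$ and $y$. So (d) follows from (b), (c) and BK. ∎

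## 3. A finite change that keeps the ray keeps the colour

Fix a colouring $f$.

**Lemma 5.** *Let $U'$ be obtained from $U$ by independently resampling the labels in a fixed finite set $S$. Almost surely, for every $x$,*
$$R(x,U)=R(x,U')\quad\Longrightarrow\quad f(x,U)=f(x,U').$$

*Proof.* For $p>p_c$, put two vertices in the same *block* if their rays have the same first vertex in $H_p$. Blocks are finite, and each lies in one tree. Let $Q_p(x)$ be the block of $x$.

Let $p\downarrow p_c$ along a sequence. Since $\theta(p)\to0$, each vertex eventually lies outside $H_p$. The block $Q_p(x)$ contains the part of $R(x)$ before $H_p$, so $|Q_p(x)|\to\infty$.

Fix $\eta>0$. Let $h(x,U)\in[0,1]$ be obtained from $f(x,U)$ by integrating out the labels outside a ball around $x$. Choose the radius so that $\mathbb E|h(o,U)-f(o,U)|<\eta$. Let $\bar h_p(x,U)$ be the average of $h(\cdot,U)$ over $Q_p(x)$. Since $f$ is constant on blocks, mass transport gives
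$$\mathbb E|\bar h_p(x,U)-f(x,U)|\le\mathbb E\frac1{|Q_p(x)|}\sum_{y\in Q_p(x)}|h(y,U)-f(y,U)|<\eta. \tag{1}$$
The same holds for $U'$.

Now compare $U$ and $U'$.

- Only finitely many vertices have a $U$-ray that uses an edge of the finite set $\mathfrak F(U)\setminus\mathfrak F(U')$. Call this set of vertices $W$. Every vertex outside $W$ has the same ray in both labellings.
- For $p$ close to $p_c$, no infinite $p$-cluster of either labelling touches $S$. Then $H_p(U)=H_p(U')$.
- We have $h(y,U)=h(y,U')$ for all but finitely many $y$.

Suppose that $R(x,U)=R(x,U')$. For $p$ close to $p_c$, the two blocks of $x$ then agree outside $W$. Their sizes tend to infinity, so $\bar h_p(x,U)-\bar h_p(x,U')\to0$. By (1) and bounded convergence, the probability that the rays agree and the colours differ is at most $2\eta$. Let $\eta\to0$. ∎

## 4. Coloured capacity and the insertion inequality

Let $a\in\{0,1\}$ and $p>p_c$. For a finite set $K\subset V$ and $z\in K$, define the event
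$$M_z=\{z\in H_p,\ f(z,U)=a,\ R(z)\cap K=\{z\}\}.$$
Put
$$\operatorname{cap}^a_p(K)=\sum_{z\in K}\mathbb P(M_z),\qquad \theta^a(p)=\mathbb P(o\in H_p,\ f(o,U)=a).$$

The events $\{z\in K_n\}$ and $M_z$ need not be monotone in the labels. They nevertheless satisfy an inequality of BK type.

**Lemma 6.** *Let $\mathcal E$ be an increasing event for sets of edges, whose occurrence always has a finite witness. Then*

- *(a) $\mathbb P(z\in K_n,\ \omega_p\setminus\gamma(z)\in\mathcal E)\le\mathbb P(z\in K_n)\,\mathbb P(\omega_p\in\mathcal E)$;*
- *(b) $\mathbb P(M_z,\ \omega_p\setminus R(z)\in\mathcal E)\le\mathbb P(M_z)\,\mathbb P(\omega_p\in\mathcal E)$.*

*Proof.* By monotone convergence, we may assume that $\mathcal E$ depends only on a finite set $S$ of edges.

(a) Fix a path $\gamma$ from $o$ to $z$, with edges $e_1,\dots,e_j$. We claim that raising labels off $\gamma$ preserves the event $\{z\in K_n,\ \gamma(z)=\gamma\}$.

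Let $D_i$ be the set invaded just before $e_i$ is crossed in the original labelling. After the change, $e_i$ is still the least edge leaving $D_i$. Suppose the new invasion occupies a subset of $D_i$ that contains the first endpoint of $e_i$. Then it stays in $D_i$ until it crosses $e_i$. By induction on $i$, it reaches $z$ through $\gamma$, having invaded at most $|D_j|+1\le n$ vertices. This proves the claim.

Condition on the labels on $\gamma$. The event $\{\omega_p\setminus\gamma\in\mathcal E\}$ is decreasing in the other labels, and has probability at most $\mathbb P(\omega_p\in\mathcal E)$. Apply Harris's inequality and sum over $\gamma$.

(b) Condition on the labels outside $S$, and ignore null sets. By (I3), only countably many rays $\gamma=R(z)$ occur as the labels in $S$ vary. By Lemma 5 and Fubini's theorem, $f(z,U)$ is constant on each event $\{R(z)=\gamma\}$. By one-endedness, that event equals $\{\gamma\subset\mathfrak F\}$.

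Hence $M_z$ is a countable disjoint union of events of the form
$$\{\gamma\subset\mathfrak F,\ \gamma\text{ is $p$-open}\}.$$
By the definition of $\mathfrak F$, each such event is increasing in the labels on $S\setminus\gamma$. Condition on the labels on $S\cap\gamma$, apply Harris's inequality as in (a), and sum over $\gamma$. ∎

For $X\subset K$, define the *energy*
$$\Phi_r(X,K)=\sum_{z\in K}\Big(\sum_{x\in X}T_r(z,x)\Big)^2 .$$
It is increasing in both sets.

**Lemma 7.** *Let $p=p_c+1/r<1$, where $r$ is a positive integer, and let $\emptyset\ne X\subset K$. Then*
$$\operatorname{cap}_p^a(K)\ge c\,\theta^a(p)\min\Big\{\frac{|X|^2}{\Phi_r(X,K)},\ r^2\Big\}.$$

*Proof.* Suppose $x\in X$ lies in $H_p$ and has colour $a$. Let $z$ be the last vertex of $R(x)$ in $K$. Then $M_z$ occurs, and $x$ is joined to $z$ in $\omega_p\setminus R(z)$. By Lemma 6(b),
$$\theta^a(p)\le\sum_{z\in K}\tau_p(x,z)\,\mathbb P(M_z).$$
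Sum over $x\in X$ and apply Lemma 4(d). Then use Cauchy–Schwarz and the bound $\mathbb P(M_z)\le\theta^a(p)$ to get
$$\theta^a(p)|X|\le C\sqrt{\theta^a(p)\operatorname{cap}^a_p(K)\,\Phi_r(X,K)}+Cr^{-2}|X|\operatorname{cap}^a_p(K).$$
One of the two terms on the right is at least half of the left side. Either case gives the claim. ∎

The next lemma is our version of the pivotal insertion of [LS].

**Lemma 8.** *Let $p_c<p<u<1$, let $m\ge0$, and let $\mathcal A\in\mathcal F_m$. Let $\rho\ge\max(m,1)$ be a stopping time such that $\ell_\rho>u$ on $\{\rho<\infty\}$. Then*
$$\mathbb P(\mathcal A,\ f(o,U)=a)\ge(u-p)\Big(\mathbb E\big[\operatorname{cap}_p^a(K_\rho);\ \mathcal A,\ \rho<\infty\big]-m\Big).$$

*Proof.* For an oriented edge $e=(z,y)$, define
$$B_e=\mathcal A\cap\{\rho<\infty,\ z\in K_\rho\setminus K_m,\ y\notin K_\rho,\ y\in H_p,\ f(y,U)=a\},$$
$$B'_e=\mathcal A\cap\{f(o,U)=a,\ \text{the invasion first enters }H_p\text{ through }e\}.$$
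The events $B'_e$ are disjoint. It therefore suffices to prove the following two inequalities:
$$\mathbb P(B'_e)\ge(u-p)\,\mathbb P(B_e), \tag{2}$$
$$\sum_e\mathbb P(B_e)\ge\mathbb E\big[\operatorname{cap}_p^a(K_\rho);\ \mathcal A,\ \rho<\infty\big]-m. \tag{3}$$

*Proof of (2).* Resample the label of $e$ to obtain $U'$. Suppose that $U\in B_e$ and $U'(e)\in(p,u)$. This has probability $(u-p)\mathbb P(B_e)$.

Under $U$, every edge leaving $K_\rho$ has label above $u$. So $K_\rho\cap H_p=\emptyset$, and the resampling changes neither $\omega_p$ nor the labels on it. The new invasion agrees with the old one until it crosses $e$, and it crosses $e$ at step $\rho$ at the latest. Thus it first enters $H_p$ through $e$. The edge $e$ does not touch $K_m$, so $\mathcal A$ still holds.

Whether a $p$-open edge lies in $\mathfrak F$ depends only on $\omega_p$ and its labels. So the $p$-open ray $R(y)$ is unchanged, and Lemma 5 gives $f(y,U')=a$. Under $U'$, the vertices $o$ and $y$ lie in the same tree. Hence $U'\in B'_e$. Since $U'$ has the law of $U$, (2) follows.

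*Proof of (3).* Fix a finite set $K$ and $z\in K$. The event
$$D=\mathcal A\cap\{\rho<\infty,\ K_\rho=K,\ z\notin K_m\}$$
depends only on the labels of edges touching $K$. Resample all these labels to obtain $U'$, which is independent of $D$.

Suppose that $U\in D$ and $U'\in M_z$. Let $y$ be the vertex following $z$ on $R(z,U')$. Then $f(y,U')=a$, and $R(y,U')$ is $p$-open and avoids $K$.

Let $e'$ be an edge of $R(y,U')$. Under $U$, all edges leaving $K$ have labels above $p$. So the clusters of the endpoints of $e'$, formed by labels below $U(e')$, avoid $K$. They are therefore contained in the corresponding clusters for $U'$, and it follows that $e'\in\mathfrak F(U)$.

Thus $R(y,U)=R(y,U')$, and Lemma 5 shows that $U\in B_{(z,y)}$. Hence
$$\sum_y\mathbb P(B_{(z,y)},\ K_\rho=K)\ge\mathbb P(D)\,\mathbb P(M_z).$$
Sum over $z$ and $K$. The vertices of $K_m$ contribute at most $m$ to the capacity, so (3) follows. ∎

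## 5. The energy of the invaded set

**Lemma 9.** *Let $n\ge1$ and $1\le L\le r$ be integers, and let $s=\min(1,p_c+1/L)$. Then*
$$\mathbb E\,\Phi_r(K_n\cap H_s,K_n)\le Cn(r/L)^2.$$

*Proof.* The energy is the sum of $T_r(z,x)T_r(z,x')$ over $z\in K_n$ and $x,x'\in K_n\cap H_s$, with repetitions allowed.

**Step 1: classifying the triples.** We claim that each triple has an ordering $(y_1,y_2,y_3)$ and an *anchor* $v\in K_n$ such that $\omega_s\setminus\gamma(v)$ contains one of the following systems of edge-disjoint paths. Here $y\sim y'$ denotes a path of length at most $8L$, possibly zero, and "arm" means $L$-arm.

| Type | Anchor | Paths |
|---|---|---|
| A | $w$ | $w\sim y_3$, $w\sim w'$, $w'\sim y_1$, $w'\sim y_2$ |
| B1 | $w$ | $w\sim y_1$, $w\sim y_2$, an arm from $y_3$ |
| B2 | $y_3$ | $w\sim y_1$, $w\sim y_2$, an arm from $w$ |
| C | $y_3$ | an arm from $y_1$, an arm from $y_2$ |

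All paths will be taken in the subtree described in (F), so they are $s$-open. Distances and segments $[y,y']$ refer to the invasion tree. Call a pair *close* if both vertices lie in $H_s$ and their distance is at most $4L$.

*At least two pairs are close.* Then all three vertices lie in $H_s$, at mutual distances at most $8L$. Let $w$ be the last common ancestor of all three. Choose $y_1,y_2$ to be a pair whose last common ancestor $w'$ is deepest. This gives type A.

*Exactly one pair, $y_1,y_2$, is close.* Suppose first that $y_3\notin H_s$. Then $\gamma(y_3)$ avoids $H_s$. The subtree in (F) is infinite, so it contains an arm from some $w\in[y_1,y_2]$ that uses no edge of $[y_1,y_2]$. This gives type B2.

Suppose instead that $y_3\in H_s$. Let $w$ be the last common ancestor of $y_1$ and $y_2$. The distance from $y_3$ to $[y_1,y_2]$ exceeds $2L$. So one of the two legs descending to $y_3$ and to $w$ from their last common ancestor is longer than $L$. Its last $L$ edges form the required arm. The leg to $y_3$ gives type B1, and the leg to $w$ gives type B2.

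*No pair is close.* If $z\notin H_s$, take $y_3=z$ and use the first and last $L$ edges of $[x,x']$. Otherwise, let $y_3$ have the least depth of the three. For $i=1,2$, the path $\gamma(y_i)$ then has more than $2L$ edges outside $\gamma(y_3)$, and we use its last $L$ edges. These two arms are disjoint because $y_1$ and $y_2$ are more than $4L$ apart. Both cases give type C.

**Step 2: summing.** Fix a type, an ordering, and all the vertices involved. Apply Lemma 6(a), then BK, then Lemma 4(b) and (c). The probability of the configuration is at most $C\,\mathbb P(v\in K_n)$, multiplied by a factor $T_{8L}$ for each short path and a factor $1/L$ for each arm.

Multiply these path and arm factors by $T_r(z,x)T_r(z,x')$, and sum over all vertices except the anchor. Call the result $\Sigma$. By transitivity and mass transport, $\Sigma$ depends neither on which vertex is held fixed nor on its position. Since $\sum_v\mathbb P(v\in K_n)=n$, the contribution to the expected energy is at most $Cn\Sigma$.

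We bound $\Sigma$ using $T_j\le\tau$, Lemma 4(a) and (I2).

- Type A with $y_3=z$:
$$\Sigma\le\sum_{w'}\big(\tau^2(z,w')\big)^3\le\nabla^2.$$
- Type A with $y_3=x$ or $x'$:
$$\Sigma\le\sum_{w'}\tau(z,w')\,\tau^2(z,w')\,\tau^3(z,w')\le\nabla^2.$$
- Type B1 or B2 with $y_3=z$:
$$\Sigma\le L^{-1}\sum_xT_{8L}(w,x)\,\tau^3(x,w)\le C\nabla.$$
- Type B1 or B2 with $y_3=x$ or $x'$: summing over $y_3$ first leaves a triangle, so $\Sigma\le C\nabla r/L$.
- Type C: summing over $x$ and $x'$ gives $\Sigma\le C(r/L)^2$.

Since $r\ge L$, each of these is at most $C(r/L)^2$. ∎

## 6. Proof of Theorem 3

We may assume that $t$ is large.

**Step 1: one scale.** For integers $m,L\ge1$, put
$$s=\min(1,p_c+1/L),\qquad u=p_c+\frac1{8L},\qquad \Lambda=\frac{\sqrt m}L,$$
and define
$$D(m,L)=\{\lambda_m\le s,\ \ \ell_k>u\text{ for some }k\in[2m,4m]\}.$$
We claim that
$$\mathbb P(D(m,L))\le C\Lambda^{-2/5}. \tag{4}$$

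We may assume that $u<1$ and $\Lambda^{2/5}\ge16$. Put $r=\lceil L\Lambda^{2/5}\rceil$ and $p=p_c+1/r$, so that $u-p\ge1/(16L)$. Let $\Phi=\Phi_r(K_{4m}\cap H_s,K_{4m})$. By Lemma 9 and Markov's inequality,
$$\mathbb P(\Phi>m^2/r^2)\le\frac{Cr^4}{mL^2}\le C\Lambda^{-2/5}.$$

Let $\rho=\min\{k\ge2m:\ell_k>u\}$. On $D(m,L)$ we have $\rho\le4m$, and (F) gives $|K_\rho\cap H_s|\ge m$. Use the constant colouring $f\equiv a$. If also $\Phi\le m^2/r^2$, then Lemma 7 and (I1) give
$$\operatorname{cap}^a_p(K_\rho)\ge c\,\theta(p)r^2\ge cr.$$
Lemma 8, applied to the sure event in $\mathcal F_0$, now yields
$$\mathbb P(D(m,L),\ \Phi\le m^2/r^2)\le CL/r\le C\Lambda^{-2/5}.$$
This proves (4).

**Step 2: the upper bound.** Suppose that $\lambda_n-p_c>t/\sqrt n$. Choose $k\ge1$ maximizing $(\ell_k-p_c)\min(k,n)$. The maximum exists because $\limsup_k\ell_k\le p_c$, and it exceeds $t\sqrt n$. Put $\delta=\ell_k-p_c\in(0,1)$. Then $k>t\ge2$.

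Let $m$ be the power of two with $2m\le k<4m$. By maximality, $\lambda_m\le p_c+4\delta$. Let $L$ be the largest power of two not exceeding $\max(1,1/(4\delta))$. Then $D(m,L)$ occurs. Moreover $L\le1/\delta$, so
$$\frac{\sqrt m}L\ge\delta\sqrt m\ge\frac t4\max\Big(\frac mn,\frac nm\Big)^{1/2}.$$

Sum (4) over all powers of two $L,m$ for which $\sqrt m/L$ is at least the right side. The sum over $L$, and then the sum over $m$, are both geometric. We obtain
$$\mathbb P(\lambda_n-p_c>t/\sqrt n)\le Ct^{-2/5}. \tag{5}$$

**Step 3: the lower bound.** Apply (5) at each power of two $j\le n$, with $t(n/j)^{1/4}$ in place of $t$. Outside an event of probability $Ct^{-2/5}$, this gives
$$\lambda_i\le p_c+b_i\quad\text{for all }i\le n,\qquad b_i:=2tn^{1/4}i^{-3/4}. \tag{6}$$

Let $Y$ count the edges that are first touched by $v_i$, for some $i\le n$, and have label in $(p_c,p_c+b_i]$. Such labels are uniform given $\mathcal F_{i-1}$, so
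$$\mathbb EY\le C\sum_{i\le n}b_i\le Ct\sqrt n.$$

Call a step $k$ a *trial* if $\ell_k>p_c$. The edge crossed at step $k$ was first touched at some time $i\le k$, and its label is at most $\lambda_i$. So on the event (6), there are at most $Y$ trials before time $n$. By Markov's inequality, there are at most $t^2\sqrt n$ such trials, except with probability $Ct^{-2/5}$.

Put $u=p_c+t^{-3}n^{-1/2}$, and suppose that $\lambda_n\le u$. By (F), either $o\in H_u$, or at some trial $k<n$ the vertex $v_{k+1}$ has an infinite $u$-open path avoiding $K_k$. The successive trials are stopping times. At each one, this event has conditional probability at most $\theta(u)$. Therefore
$$\mathbb P(\lambda_n\le u)\le Ct^{-2/5}+(1+t^2\sqrt n)\,\theta(u)\le Ct^{-2/5},$$
by (I1). Together with (5), this proves the theorem. ∎

## 7. Proof of Theorem 1

By transitivity, it suffices to show that $f(o,U)$ is almost surely constant. Suppose instead that each colour has probability at least $\alpha>0$.

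**Step 1: the invasion determines the colour.** Let $\mathcal F_\infty=\sigma(\bigcup_n\mathcal F_n)$. Given $\mathcal F_\infty$, the labels of the edges that touch no invaded vertex are independent and uniform. Resampling finitely many of them leaves the invasion, and hence $R(o)$, unchanged. By Lemma 5 it also leaves $f(o,U)$ unchanged.

Kolmogorov's zero–one law, applied conditionally on $\mathcal F_\infty$, shows that $f(o,U)$ is $\mathcal F_\infty$-measurable up to a null set.

**Step 2: one colour has large capacity at infinitely many scales.** Fix a large integer $t$, depending on $\alpha$. For large $n$, set
$$L=\lfloor\sqrt n/t\rfloor,\qquad s=p_c+1/L,\qquad u=p_c+t^{-3}(2n)^{-1/2},$$
$$r=\lceil2/(u-p_c)\rceil,\qquad p=p_c+1/r,\qquad N=2t^8n.$$
Then $1\le r/L\le Ct^4$ and $u-p\ge1/r$.

By Theorem 3, Lemma 9 and Markov's inequality, we can choose $t$, and then a constant $J$, both independent of $n$, such that the event
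$$\mathcal G_n=\big\{\lambda_n\le s,\quad \lambda_{2n}>u\ge\lambda_N,\quad \Phi_r(K_N\cap H_s,K_N)\le Jn\big\}$$
has probability at least $1-\alpha/2$ for all large $n$.

Let $\rho=\min\{k\ge2n:\ell_k>u\}$. On $\mathcal G_n$ we have $\rho<N$ and $|K_\rho\cap H_s|\ge n$. Choose a colour $a_n$ with
$$\theta^{a_n}(p)\ge\theta(p)/2\ge c/r.$$
By Lemma 7, on $\mathcal G_n$,
$$(u-p)\operatorname{cap}^{a_n}_p(K_\rho)\ge\frac c{r^2}\min\{n/J,\ r^2\}\ge\kappa, \tag{7}$$
where $\kappa>0$ does not depend on $n$. Fix a colour $a$ such that $a_n=a$ for infinitely many $n$.

**Step 3: the contradiction.** Let $0<\eta<\min(1,\kappa)\,\alpha/4$. By Step 1, there are $m$ and $\mathcal A\in\mathcal F_m$ such that
$$\mathbb P\big(\mathcal A\,\triangle\,\{f(o,U)\ne a\}\big)<\eta .$$
Then $\mathbb P(\mathcal A\cap\mathcal G_n)\ge\alpha/4$. For large $n$ with $a_n=a$, Lemma 8 and (7) give
$$\eta>\mathbb P(\mathcal A,\ f(o,U)=a)\ge\frac{\kappa\alpha}4-m(u-p).$$
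As $n\to\infty$, we have $u-p\to0$ while $m$ stays fixed. Hence $\eta\ge\kappa\alpha/4$, contradicting the choice of $\eta$. ∎
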